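\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\backslash}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
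\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Quantum unique ergodicity in every weight]{Arithmetic quantum unique ergodicity in every weight for compact quaternionic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mass of holomorphic Hecke eigenforms on a compact Shimura curve equidistributes as the weight grows. More generally, we prove equidistribution, with a rate, for all Hecke eigenfunctions of high frequency on the adelic quotient of a quaternion division algebra over a number field. An amplifier applied to the two absolute values of a matrix-valued eigenfunction takes the place of both measure rigidity and Fourier expansions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
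We settle the holomorphic Quantum Unique Ergodicity Conjecture for compact arithmetic surfaces. Let $\Gamma\subset\SL_2(\R)$ be the group of units of norm one in an Eichler order of an indefinite quaternion division algebra over $\Q$. The surface $Y=\Gamma\bs\HH^{(2)}$ is compact, and we let $d\vol$ be its hyperbolic probability measure.

\begin{thm}\label{thm:holo}
Let $\psi$ be a holomorphic Hecke eigenform of weight $k$ for $\Gamma$, scaled so that $y^k|\psi|^2d\vol$ is a probability measure. Then for every $f\in C^\infty(Y)$ we have, as $k\to\infty$,
$$
\int_Y f\,y^k|\psi|^2\,d\vol=\int_Y f\,d\vol+O_f\big((\log\log\log k)^{-1/2}\big).
$$
\end{thm}

Holomorphy plays no part in the proof, which applies to any quaternion division algebra $D$ over any number field $F$. Let
$$
X=D^\times\A^\times\bs D_\A^\times ,
$$
a compact space carrying an invariant probability measure and an action of the group
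$$
G=\SL_2(\R)^{r}\times\SL_2(\CC)^{s}\times\SU(2)^{t}
$$
of elements of norm one in $D\otimes_\Q\R$. Let $\Delta\ge0$ be the elliptic Laplacian of $G$, and fix a compact open subgroup $K$ of the finite part of $D_\A^\times$. By a \emph{character} of $X$ we mean a function $\chi\circ\Nrd$ with $\chi$ an idele class character and $\chi^2=1$. Hecke eigenfunctions may have any unitary central character; see Section~\ref{sec:notation} for the definitions.

\begin{thm}\label{thm:main}
Let $f\in C^\infty(X/K)$ be orthogonal to the characters of $X$. Let $\phi$ be a normalized $K$-invariant Hecke eigenfunction lying in the spectral subspace $\{\Delta\ge\lambda\}$, with $\lambda$ large. Then
$$
\int_X f|\phi|^2\ll_{D,K,f}(\log\log\log\lambda)^{-1/2}.
$$
\end{thm}

The condition on $f$ is there because of dihedral forms. If $\chi$ is a nontrivial $K$-invariant character, then $\chi\phi$ is orthogonal to $\phi$ unless the Hecke eigenvalues of $\phi$ vanish wherever $\chi=-1$. Outside this case, the theorem says that $|\phi|^2dx$ tends to the uniform measure.

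The theorem covers holomorphic forms on all compact quaternionic Shimura varieties, as soon as one of the weights is large. It also covers cohomological forms on compact congruence hyperbolic $3$-manifolds, Hecke--Maass forms, and forms of mixed type. No differential equation is imposed on $\phi$. Since $\Delta$ has discrete spectrum, $\int f|\phi_j|^2\to0$ for \emph{every} orthonormal sequence of Hecke eigenfunctions in $L^2(X/K)$.

The level may grow as well.

\begin{thm}\label{thm:level}
Let $f$ be as in Theorem~\ref{thm:main} and fix $\nu$. Let $\n$ be an ideal with at most $\nu$ prime factors, prime to the level of $K$ and to the discriminant of $D$. Let $\phi\in L^2(X)$ be a normalized Hecke eigenfunction for the subgroup $K_0(\n)\subset K$ which is new at every prime dividing $\n$, and suppose that $\Delta\phi=\lambda\phi$. Then, as $\lambda+\N\n\to\infty$,
$$
\int_X f|\phi|^2\ll_{D,K,f,\nu}\big(\log\log\log(\lambda+\N\n)\big)^{-1/2}.
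$$
\end{thm}

\subsection{Context: QUE for Maass forms and for holomorphic forms}
The Quantum Unique Ergodicity (QUE) Conjecture is due to Rudnick and Sarnak \cite{RS}. Lindenstrauss \cite{Lin} proved it for Hecke--Maass forms on compact congruence surfaces. Shem-Tov and Silberman \cite{SS} extended this to congruence quotients of $(\HH^{(2)})^r\times(\HH^{(3)})^s$ by showing that Hecke eigenfunctions cannot concentrate near the submanifolds which measure rigidity leaves open. For later work in dimension four see \cite{SS4,dFS}. These arguments start from the invariance of the limit measure under a diagonal flow. The limit measures of holomorphic forms have no such invariance a priori.

For $\SL_2(\mathbb Z)$ the holomorphic conjecture was proved by Holowinsky and Soundararajan \cite{HS}. Their method was carried over to $\GL_2$ over number fields by Marshall \cite{Mar} and Nelson \cite{NelH}, and to growing level in \cite{NPS}. It has two halves: a weak subconvexity bound, and a sieve applied to the Fourier expansion at a cusp.

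A compact surface has no cusp, and there the conjecture has remained open; it is Conjecture~1.1 of Nelson's paper \cite{Nel}. By Watson's formula \cite{Wat} it would follow from a subconvex bound, and Sarnak \cite{Sar} proved such a bound for dihedral forms. As explained in \cite{Nel}, weak subconvexity \cite{Sou} suffices when the logarithmic mean of the squares of the Hecke eigenvalues at the primes $p\le k$ exceeds $\frac12$ by a fixed amount. Nelson reduces the general case to a bound for sums of Hecke eigenvalues along irreducible quadratic polynomials, and explains why the sieve does not supply that bound.

\subsection{Discussion}
One theme of \cite{SS} is that the Hecke relations alone, with no differential equation, prevent an eigenfunction from concentrating on a small \emph{set}. We show that they also prevent it from concentrating on a small \emph{subspace} of the functions on a piece of a Hecke orbit, and that this stronger statement implies equidistribution. There are three steps.
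\begin{enumerate}
\item A function of high frequency has many nearly orthogonal translates by small elements of $G$. This is the quasirandomness familiar from \cite{SX,Gow}.
\item The restriction of $\phi$ to a suitable finite piece of a Hecke orbit lies close to an explicit subspace. The compression of $f$ to that subspace is small away from an exceptional subspace of tiny dimension.
\item A quasirandom eigenfunction has almost no mass on such a subspace.
\end{enumerate}
The gain in the second step comes from the divergence of $\sum1/p$, as it does in the sieve of \cite{HS} and in work on correlations of multiplicative functions \cite{Tao,HeR}. The third step descends from the amplification arguments of \cite{RS,IS,BL,SS}. Its main external input is the log-free zero density estimate of Thorner and Zaman \cite{TZ}. We assume neither the Ramanujan conjecture nor any lower bound for Hecke eigenvalues.

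It is essential that $D$ be a division algebra, because the cancellation proved in Section~\ref{sec:amp} fails for Eisenstein series. So we say nothing about the non-compact quotients treated in \cite{SS,HS}. We also use the Hecke operators of $D^\times$ at all good primes, whereas \cite{SS} needs only those of the norm one group at split primes.

\subsection{Sketch of the proof of Theorem~\ref{thm:main}}
Take $F=\Q$ and suppose that $T_p\phi=0$ for all small $p$, a case far out of reach of weak subconvexity. Let $W$ be the product, over primes $p\ll\log\lambda$, of the sets of neighbors of the origin in the Bruhat--Tits trees. For each $x\in X$ the function $\omega\mapsto\phi(x\omega)$ on $W$ sums to zero in every coordinate. Let $\Pi$ be the projection onto the functions with this property, and let $f_x$ be multiplication by $f(x\omega)$. We show that $\Pi f_x\Pi$ is small on functions supported in a Hamming ball of moderate radius. This bounds high moments of $\Pi f_x\Pi$, and hence the number of its large eigenvalues.

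The frequency enters when we bound the mass of $\phi$ on the corresponding eigenvectors. Consider the matrix
$$
\Phi(x)=\big(\phi(x\omega h)\big)_{\omega,h},
$$
where $h$ ranges over a neighborhood of the identity in $G$. Concentration on a small subspace of $\CC^W$ would force $\Phi(x)$ to have very large singular values.

To see why this cannot happen, think first of a scalar eigenfunction living on a tiny set. Its absolute value is almost orthogonal to the constants. By the triangle inequality, the absolute value also correlates positively with its own Hecke translates, prime after prime. This contradicts the prime number theorem for the cusp forms in its spectral expansion, provided that theorem is available.

A matrix has two absolute values, $|\Phi^*|$ and $|\Phi|$, and the Hecke correlation of $\Phi$ is at most the geometric mean of theirs. The second has high frequency, and for it we use only a Rankin--Selberg upper bound. The first has \emph{low} frequency, because $h$ has been integrated out, and its level involves only the primes used to build $W$. That level is still far larger than the length of the amplifier. However, we are free to discard about half of these primes, and doing so at random removes every $L$-function with a zero too close to $1$.

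\subsection{Organization of the paper}
Section~\ref{sec:notation} fixes notation and collects the results we quote. In Section~\ref{sec:quasi} we deduce all three theorems from a single statement, Theorem~\ref{thm:tech}. Section~\ref{sec:stars} counts the large eigenvalues of $\Pi f_x\Pi$, and Section~\ref{sec:amp} constructs the amplifier and selects the primes. These are combined in Section~\ref{sec:proof}.

\section{Notation and background}\label{sec:notation}

\subsection{The adelic quotient}
We write $K=K_S\times\prod_{\p\notin S}K_\p$, where $S$ is the finite set of primes dividing the level of $K$ or the discriminant of $D$, and $K_\p\simeq\GL_2(\mathcal O_\p)$. From now on, primes lie outside $S$ unless we say otherwise. For an ideal $\m$ prime to $S$, let $K(\m)\subset K$ be the principal congruence subgroup and put $K_\m=\prod_{\p\mid\m}K_\p$. The characters of $X$ take the values $\pm1$. The number of those fixed by $K(\m)$ is bounded in terms of $K$ and the number of prime factors of $\m$.

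The space $X/K$ is a finite union of $G$-orbits. In the Lie algebra of each factor $G_v$ of $G$, choose a basis which is orthonormal for the inner product given by the Killing form and the standard Cartan involution. Call the union of these bases $\{Y_l\}$. It defines a left-invariant metric on $G$, and we set
$$
\Delta=-\sum_lY_l^2=\sum_v\Delta_v,\qquad\norm{\nabla\phi}^2=\sum_l\norm{Y_l\phi}^2 .
$$
We write $(g.\phi)(x)=\phi(xg)$, and $\kappa.\phi=\int\kappa(g)\,g.\phi\,dg$ for an integrable function $\kappa$.

\subsection{Hecke operators}
For $j=1,2$ let $\Sigma_{\p^j}=K_\p\diag(\varpi_\p^j,1)K_\p/K_\p$ and
$$
T_{\p^j}\phi=\N\p^{-j/2}\sum_{g\in\Sigma_{\p^j}}g.\phi .
$$
We call $\Sigma_\p$ the \emph{star} at $\p$. It has $\N\p+1$ elements, and $K_\p$ acts on it as on the projective line over the residue field. The action is doubly transitive, and the stabilizer of any two points maps onto $\mathcal O_\p^\times$ under the determinant. A character fixed by such a stabilizer is therefore fixed by $K_\p$.

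A \emph{Hecke eigenfunction of level $\n$} is a function $\phi$ on $D^\times\bs D_\A^\times/K(\n)$ which transforms under $\A^\times$ by a unitary character, has $|\phi|\in L^2(X)$, and is an eigenfunction of $T_\p$ for all $\p\nmid\n$. It is \emph{normalized} if $\norm\phi=1$. It is then an eigenfunction of the whole spherical Hecke algebra at each such $\p$. This has two standard consequences. For distinct primes $\p\nmid\n$ and $g_\p\in D_\p^\times$,
\begin{equation}\label{eq:mult}
\Big\langle\Big(\prod_\p g_\p\Big).\phi,\phi\Big\rangle=\prod_\p\ip{g_\p.\phi}{\phi}.
\end{equation}
Also, the eigenvalues $a(\p^j)$ of $T_{\p^j}$ satisfy $|a(\p)^2-a(\p^2)|=1+\N\p^{-1}$, so that, as in \cite{IS},
\begin{equation}\label{eq:iwaniec}
|a(\p)|+|a(\p^2)|\ge1.
\end{equation}

\subsection{The spectrum and its $L$-functions}\label{sec:spectrum}
The space $L^2(X)$ is the direct sum of the characters and of infinite-dimensional irreducible representations $\sigma$. By the Jacquet--Langlands correspondence, we may regard each $\sigma$ as a cuspidal representation of $\GL_2(\A)$ with trivial central character. Let $\Omega_\sigma$ be the bottom of the spectrum of $\Delta$ on $\sigma$. The Casimir eigenvalues of $\sigma$ are $O(\Omega_\sigma)$, so its archimedean conductor is $(2+\Omega_\sigma)^{O(1)}$. If $\sigma$ has a $K(\m)$-fixed vector, then its conductor exponent is $O(1)$ at the primes of $S$ and at most $2\operatorname{ord}_\p\m$ elsewhere. Its analytic conductor thus satisfies
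\begin{equation}\label{eq:cond}
\log C(\sigma)\ll\log\N\m+\log(2+\Omega_\sigma).
\end{equation}

If $\sigma$ is unramified at $\p$, then $T_\p$ and $T_{\p^2}$ act on its $K_\p$-fixed vectors by real numbers $a_\sigma(\p)$ and $a_\sigma(\p)^2-1-\N\p^{-1}$. By \cite{BB} the Satake parameters have modulus at most $\N\p^{7/64}$, so
\begin{equation}\label{eq:gap}
|a_\sigma(\p)|\le2\,\N\p^{7/64}.
\end{equation}
By \cite{GJ} we have $L(s,\sigma\times\sigma)=\zeta_F(s)L(s,\Ad\sigma)$, where $\Ad\sigma$ is an isobaric sum of cuspidal representations of groups $\GL_n$, $n\le3$, with central characters of finite order. Its constituents of degree one are nontrivial quadratic characters, so $L(s,\Ad\sigma)$ is entire. Its coefficient at an unramified $\p$ is $a_\sigma(\p)^2-1$. Its local conductors are bounded by a fixed power of those of $\sigma$ \cite{BH}.

We need two facts about zeros. In both, $\pi$ ranges over the cuspidal representations of $\GL_n(\A)$, $n\le3$, with central character of finite order, and constants depend on $F$.
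\begin{enumerate}
\item[(Z1)] There is $A_0$ such that for $R\ge2$ and $0<b\le\frac12$ the functions $L(s,\pi)$ with $C(\pi)\le R$ have altogether $O(R^{A_0b})$ zeros with $\Re s>1-b$ and $|\Im s|\le R$. This is the log-free estimate of \cite{TZ}.
\item[(Z2)] There is $c>0$ such that $L(s,\pi)\ne0$ for $\Re s\ge1-c/\log(C(\pi)(|\Im s|+3))$, except possibly for one real zero when $\pi$ is a character with $\pi^2=1$. This is the standard zero-free region \cite[Thm.~5.10]{IK}, together with the absence of exceptional zeros for $n=2$ \cite{HoR} and $n=3$ \cite{Ban}.
\end{enumerate}

\subsection{Hilbert--Schmidt operators}
For operators of finite rank between two Hilbert spaces, write $\ip AB=\Tr AB^*$ and $\norm A^2=\ip AA$. The operator norm is $\norm A_\op$, and $|A|=(A^*A)^{1/2}$. For $t>0$, let $A^{(t)}$ be obtained from $A$ by replacing each singular value $s$ with $\max(s-t,0)$. The first two parts of the next lemma are due to Araki and Yamagami \cite{AY}.

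\begin{lem}\label{lem:HS}
We have
\begin{enumerate}
\item $|\ip AB|^2\le\ip{|A|}{|B|}\ip{|A^*|}{|B^*|}$, and both factors are nonnegative;
\item $\norm{|A|-|B|}^2+\norm{|A^*|-|B^*|}^2\le2\norm{A-B}^2$;
\item $\norm{A^{(t)}-B^{(t)}}\le\norm{A-B}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take singular value decompositions $A=\sum s_iu_iv_i^*$ and $B=\sum s'_ju'_jv_j'^*$. Then $\ip AB=\sum s_is'_j\langle u_i,u'_j\rangle\langle v'_j,v_i\rangle$, and (1) is the Cauchy--Schwarz inequality. It gives $2\Re\ip AB\le\ip{|A|}{|B|}+\ip{|A^*|}{|B^*|}$, which is (2). Finally, $A-A^{(t)}$ is the point nearest to $A$ in the convex set $\{\norm\cdot_\op\le t\}$. The identity minus the projection to a closed convex set in Hilbert space is $1$-Lipschitz, and (3) follows.
\end{proof}

For operator-valued functions on $X$, inner products and norms include integration over $X$.

\section{Quasirandomness}\label{sec:quasi}
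Here we reduce the theorems of the introduction to one statement. Let $H=G\times K_\n$, where $K_\n$ has volume one.

\begin{defn}
A normalized Hecke eigenfunction $\phi$ of level $\n$ is \emph{$Q$-quasirandom} if $\norm{\kappa.\phi}\le Q^{-1}\norm\kappa_2$ for every $\kappa\in L^2(H)$ supported in the product of the unit ball of $G$ with $K_\n$.
\end{defn}

\begin{thm}\label{thm:tech}
Fix $A\ge1$ and let $f$ be as in Theorem~\ref{thm:main}. Let $\phi$ be a $Q$-quasirandom Hecke eigenfunction of level $\n$, with $Q$ large. Suppose that $\n$ has at most $A$ prime factors and that $\N\n+\norm{\nabla\phi}\le Q^A$. Then
$$
\int_Xf|\phi|^2\ll_{D,K,f,A}(\log\log\log Q)^{-1/2}.
$$
\end{thm}

\subsection{Vectors of high frequency}

\begin{lem}\label{lem:arch}
Let $\phi$ be a unit vector in the subspace $\{\Delta\ge\lambda\}$ of a unitary representation of $H$, with $\lambda$ large. Then $\norm{\kappa.\phi}\ll\lambda^{-1/12}\norm\kappa_2$ for $\kappa$ supported in the product of the unit ball of $G$ with $K_\n$.
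\end{lem}

\begin{proof}
The $\Delta_v$ commute, so after splitting $\phi$ into boundedly many orthogonal pieces we may assume that $\Delta_v\gg\lambda$ on $\phi$ for one place $v$. Integrating trivially over the other factors of $H$, we may also assume that $\kappa$ is a function on $G_v$. If $G_v=\SU(2)$, then $\phi$ involves only representations of dimension $\gg\lambda^{1/2}$, and Schur orthogonality gives the claim.

Now let $G_v=\SL_2(F_v)$, with upper unipotent subgroup $U=\{n(b)\}$, and put $d(y)=\diag(y,y^{-1})$ for $y>0$. Let $\xi,\xi'$ be unit vectors, and suppose that the spectrum of $\xi$ under $U$ lies outside the ball of radius $R$ in the dual of $F_v$. Partition this dual into unit cubes $\square$, and indicate spectral projections by a subscript. The function $b\mapsto\ip{n(b)d(y).\xi}{\xi'}$ is the Fourier transform of a measure whose variation on $\square$ is at most $\norm{(d(y).\xi)_\square}\norm{\xi'_\square}$. Integrating over fixed compact ranges, we get
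$$
\iint|\ip{n(b)d(y).\xi}{\xi'}|^2\,db\,dy\ll\sum_\square\norm{\xi'_\square}^2\int\norm{(d(y).\xi)_\square}^2dy\ll R^{-1}.
$$
The last bound holds because $d(y)$ dilates a given frequency of size at least $R$ into a given cube only for $y$ in a set of measure $O(1/R)$. Since $\xi'$ is arbitrary, the Iwasawa decomposition gives
\begin{equation}\label{eq:high}
\norm{\kappa.\xi}\ll R^{-1/2}\norm\kappa_2 .
\end{equation}
The same holds with $U$ replaced by any conjugate.

Choose conjugates $U_1,U_2,U_3$ whose Lie algebras span that of $G_v$. Let $b_i$ be the averaging operator of a smooth probability density on $U_i$ at scale $\lambda^{-1/3}$. Then
$$
\phi=(1-b_1)b_2b_3\phi+(1-b_2)b_3\phi+(1-b_3)\phi+b_1b_2b_3\phi .
$$
Up to an error $O(\lambda^{-1/6})$, the $i$th term has $U_i$-spectrum outside the ball of radius $\lambda^{1/6}$, so \eqref{eq:high} applies to it. The product $b_1b_2b_3$ averages against a smooth density on $G_v$ at scale $\lambda^{-1/3}$. Hence $\norm{b_1b_2b_3\Delta_v}_\op\ll\lambda^{2/3}$, and the last term has norm $O(\lambda^{-1/3})$.
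\end{proof}

\subsection{Deduction of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $f$ is real. Put $\lambda_b=\lambda^{2^b}$ for $b\ge0$, and let $\phi_b$ be the projection of $\phi$ to $\{\lambda_b\le\Delta<\lambda_{b+1}\}$. The $\phi_b$ have the same Hecke eigenvalues as $\phi$. By Lemma~\ref{lem:arch}, Theorem~\ref{thm:tech} applies to every unit vector in the span of $\phi_b$ and $\phi_{b+1}$, with $Q=\lambda_b^{1/13}$ and $A=27$. By polarization,
$$
\ip{f\phi_b}{\phi_{b'}}\ll(\log\log\log\lambda)^{-1/2}\norm{\phi_b}\norm{\phi_{b'}}\qquad(|b-b'|\le1).
$$
For $b'\ge b+2$ we have $|\ip{f\phi_b}{\phi_{b'}}|\le\lambda_{b'}^{-1/2}\norm{\nabla(f\phi_b)}\ll\lambda_{b'}^{-1/4}$. Summing over $b$ and $b'$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holo}]
Let $K$ be the unit group of the completed order. Then $X/K\simeq\Gamma\bs\SL_2(\R)$ is connected, so the only $K$-invariant character is trivial. The form $\psi$ lifts to a Hecke eigenfunction $\phi$ with $|\phi|^2=y^k|\psi|^2$ and with $\Delta$-eigenvalue $\gg k^2$. Apply Theorem~\ref{thm:main} to $f-\int f$.
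\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
Suppose that $\p^c$ exactly divides $\n$. Since $\phi$ is new at $\p$, its $K_\p$-span is the complement of $\CC[\mathbb P^1(\mathcal O/\p^{c-1})]$ in $\CC[\mathbb P^1(\mathcal O/\p^{c})]$. This representation is irreducible \cite{Cas}, of dimension at least $\N\p^c(1-\N\p^{-2})$. So the $K_\n$-span of $\phi$ is irreducible of dimension $\gg\N\n$, and Schur orthogonality gives $\norm{\kappa.\phi}\ll\N\n^{-1/2}\norm\kappa_2$. Together with Lemma~\ref{lem:arch}, this shows that Theorem~\ref{thm:tech} applies with $Q=(\lambda+\N\n)^{1/13}$.
\end{proof}

\subsection{Parameters}
The rest of the paper proves Theorem~\ref{thm:tech}. We assume that $f$ is real, that $|f|\le1$, and that $Q$ is sufficiently large. All constants may depend on $D,K,f,A$. We use no Hecke operators at the primes dividing $\n$, and omit these primes from all sums and sets. Put
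\begin{equation}\label{eq:param}
P=c\log Q,\qquad\ell=\log P,\qquad z=\ell^{\log\ell},\qquad M=e^{\ell^3},
\end{equation}
where $c>0$ is so small that $\prod_{\N\p\le P}(\N\p+1)\le Q$. A prime is \emph{small} if $z<\N\p\le P$. By Mertens' theorem,
\begin{equation}\label{eq:mertens}
\sum_{\p\text{ small}}\N\p^{-1}\sim\log\ell\sim\log\log\log Q .
\end{equation}

\section{Products of stars}\label{sec:stars}
This section concerns the test function $f$ alone. We begin by showing that it is pseudorandom on one star and on a product of two.

\begin{lem}\label{lem:mix}
There is $c_0>0$ such that, for all distinct small primes $\p,\p'$ and all $y\in X$, the mean of $f(y\omega)$ over $\omega\in\Sigma_\p$ is $O(z^{-c_0})$, and the matrix
$$
\mathsf M_y=\big(|\Sigma_\p||\Sigma_{\p'}|\big)^{-1/2}\big(f(y\omega\omega')\big)_{\omega\in\Sigma_\p,\ \omega'\in\Sigma_{\p'}}
$$
has operator norm $O(z^{-c_0})$.
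\end{lem}

\begin{proof}
Let $\mathsf E_{\p^j}$ denote averaging over $\Sigma_{\p^j}$. By \eqref{eq:gap} it has norm $O(z^{-1/4})$ on the $K_\p$-invariant functions orthogonal to the characters. For $\omega_1,\omega_2\in\Sigma_\p$ put $f_{12}=(\omega_1.f)(\omega_2.f)$. Then
$$
b(y):=\Tr(\mathsf M_y\mathsf M_y^*)^2=|\Sigma_\p|^{-2}\sum_{\omega_1,\omega_2}\big(\mathsf E_{\p'}f_{12}(y)\big)^2 .
$$
The function $f_{12}$ is fixed by the stabilizer of $\omega_1,\omega_2$ in $K$, so only the finitely many $K$-invariant characters $\chi$ can occur in it. For these, and for $\omega_1\ne\omega_2$,
$$
|\ip{f_{12}}\chi|=|\ip{\mathsf E_{\p^2}f}{\chi f}|\ll z^{-1/4}.
$$
Thus $\norm{\mathsf E_{\p'}f_{12}}\ll z^{-1/4}$ for $\omega_1\neq\omega_2$, and $\int_Xb\ll z^{-1/2}$.

The function $b$ is nonnegative and $K$-invariant, and its derivatives along $G$ are $O(1)$. So it is at least $\frac12\max b$ on a set of measure $\gg(\max b)^{\dim G}$, which gives $(\max b)^{1+\dim G}\ll z^{-1/2}$. As $\norm{\mathsf M_y}_\op^4\le b(y)$, the second claim follows. For the first, argue in the same way with $(\mathsf E_\p f)^2$ in place of $b$.
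\end{proof}

\begin{defn}
A \emph{block} $i$ consists of one or two small primes, together with a unit vector $u_i\in\CC^{W_i}$, where $W_i$ is the disjoint union of their stars. We require that $u_i$ be constant on each star and that $|u_i|=|W_i|^{-1/2}$ everywhere.
\end{defn}

Let $I$ be a family of blocks with no primes in common. Put $W=\prod_{i\in I}W_i$, so that $|W|\le Q$. We write $x\omega=x\prod_i\omega_i$ for $\omega\in W$. The group $K$ permutes $W$. On $\CC^W=\bigotimes_i\CC^{W_i}$, let $e_i$ be the orthogonal projection onto $u_i$ in the $i$th factor, and let $f_x$ be multiplication by $f(x\omega)$. Set
$$
\cN=\sum_{i\in I}e_i,\qquad L_0=\sum_{i\in I}|W_i|^{-1}.
$$
Thus $L_0$ is the mean of the eigenvalues of $\cN$. We show that $f_x$ is almost invisible on the part of the spectrum far from this mean.

\begin{prop}\label{prop:few}
Let $\max(1,L_0)\le L\le\ell$. Let $J\subset[0,2L]$ have distance at least $L/6$ from $L_0$, and let $\Pi=\one_J(\cN)$. There is a constant $C$ such that for every $x\in X$ the operator $B_x=\Pi f_x\Pi$ has at most $e^{-\ell^4}|W|$ eigenvalues of modulus greater than $CL^{-1/2}$.
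\end{prop}

\begin{proof}
Put $m=\lceil\ell^4\rceil$ and $N=m^3$, and fix $o\in W$. We shall bound $B_x^m\delta_o$, where $\delta_o$ is the indicator function of $o$.

Let $\one_i$ be multiplication by the indicator of $\{\omega_i\ne o_i\}$, so that $d=\sum_i\one_i$ is the Hamming distance from $o$. Let $\one_{\le r}$ be multiplication by the indicator of $\{d\le r\}$. Let $c_i$ be the unit vector proportional to $\one_iu_i$, let $n_i$ be the projection onto $c_i$ in the $i$th factor, and let $Z=\prod_i(1-n_i)$. The operators $n_i$ and $\one_j$ all commute.

\emph{Step 1. If $\xi,\xi'$ are unit vectors supported in $\{d\le2N\}$ and killed by $Z$, then $\ip{f_x\xi}{\xi'}\ll Nz^{-c_0}$.}

We first claim that $\norm{n_jf_xn_i}_\op\ll z^{-c_0}$ for all $i,j$. Fix the coordinates other than $i,j$ and absorb them into $x$, obtaining a point $y\in X$. For $i=j$ we must bound $\sum|c_i(\omega_i)|^2f(y\omega_i)$. For $i\ne j$ we must bound the norm of the matrix with entries $c_i(\omega_i)\overline{c_j(\omega_j)}f(y\omega_i\omega_j)$. Both bounds follow from Lemma~\ref{lem:mix} on splitting $W_i$ and $W_j$ into stars.

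Order $I$ and put $\xi_i=n_i\prod_{j<i}(1-n_j)\xi$, and define $\xi'_i$ likewise. Then $\xi=\sum\xi_i$ is an orthogonal decomposition. Since $\xi_i=\one_i\xi_i$ and $\xi'_j=\one_j\xi'_j$, we have
$$
\ip{f_x\xi_i}{\xi'_j}=\ip{n_jf_xn_i\one_j\xi_i}{\one_i\xi'_j}\ll z^{-c_0}\norm{\one_j\xi_i}\norm{\one_i\xi'_j}.
$$
Now sum over $i,j$ by Cauchy--Schwarz, using $\sum_j\norm{\one_j\xi_i}^2\le2N\norm{\xi_i}^2$.

\emph{Step 2. We have $\norm{\Pi Z\one_{\le2N}}_\op\ll L^{-1/2}$.}

Let $\xi=Z\xi$ be a unit vector supported in $\{d\le2N\}$. Since $n_i\xi=0$, pairing $\xi$ with $u_i$ in the $i$th coordinate sees only the point $o_i$. Hence
$$
e_i\xi=|W_i|^{-1}(1-\one_i)\xi+\eta_i,
$$
where $\eta_i$ is $c_i\otimes\xi|_{\omega_i=o_i}$ times a scalar of modulus at most $|W_i|^{-1/2}$. The $\eta_i$ are orthogonal, because $n_i\eta_i=\eta_i$ and $n_i\eta_j=0$ for $j\ne i$. It follows that
$$
\norm{(\cN-L_0)\xi}\le L_0^{1/2}+2N/z\ll L^{1/2}.
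$$
On the range of $\Pi$ we have $|\cN-L_0|\ge L/6$, and the claim follows.

\emph{Step 3. For $r,s\ge0$, both $(1-\one_{\le r+s})\Pi\one_{\le r}$ and $(1-\one_{\le r+s})B_x\one_{\le r}$ have operator norm at most $e^{O(L)-s}$.}

We conjugate by an exponential weight, following Combes and Thomas \cite{CT}. Since $f_x$ commutes with $d$, it is enough to show that $\norm{e^d\Pi e^{-d}}_\op\le e^{O(L)}$. For $|\zeta|=\frac12$ we have $\zeta^\cN=\bigotimes_i(1+(\zeta-1)e_i)$. Put $\gamma=|W_i|^{-1/2}$. Conjugation by $e^d$ turns $e_i$ into $(u_i+\alpha\delta_{o_i})(u_i+\alpha'\delta_{o_i})^*$ with $\alpha,\alpha'=O(\gamma)$. With respect to $\CC u_i\oplus u_i^\perp$, the $i$th factor therefore becomes
$$
\begin{pmatrix}\zeta+O(\gamma^2)&O(\gamma)\\O(\gamma)&1+O(\gamma^2)\end{pmatrix},
$$
which has norm $1+O(\gamma^2)$. Thus $\norm{e^d\zeta^\cN e^{-d}}_\op\le e^{O(L_0)}$. Finally, $\Pi$ is the sum of the coefficients of $\zeta^k$ in $\zeta^\cN$ over the integers $k\in J\subset[0,2L]$, so Cauchy's estimate gives the claim.

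\emph{Step 4. Conclusion.}

Let $\xi$ be a unit vector supported in $\{d\le N\}$. By Step 3 and the adjoint of Step 2, the vector $\Pi\xi$ is within $O(L^{-1/2})$ of $(1-Z)\one_{\le2N}\Pi\xi$. By \eqref{eq:param} we have $Nz^{-c_0}\le\ell^{-1}$. Step 1 now gives
$$
\norm{\one_{\le N}B_x\one_{\le N}}_\op\le\epsilon,\qquad\epsilon=C'L^{-1/2},
$$
for some constant $C'\ge1$. Put $\xi_0=\delta_o$ and $\xi_{k}=\one_{\le km^2}B_x\xi_{k-1}$ for $1\le k\le m$. Then $\norm{\xi_m}\le\epsilon^m$. By Step 3 each truncation costs at most $e^{O(L)-m^2}$, and $\norm{B_x}_\op\le1$, so
$$
\norm{B_x^m\delta_o}\le\epsilon^m+me^{O(L)-m^2}\le2\epsilon^m.
$$
Summing the squares over $o$ gives $\Tr B_x^{2m}\le4\epsilon^{2m}|W|$. Hence at most $4^{1-m}|W|$ eigenvalues exceed $2\epsilon$ in modulus.
\end{proof}

\section{The amplifier and the choice of primes}\label{sec:amp}
Fix a nonzero smooth function $g\ge0$ supported in $[1,2]$. For $j=1,2$ define
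$$
\tau_j=\sum_\q\theta_\q T_{\q^j},\qquad\theta_\q=\frac{\log\N\q}{M}\,g\Big(\frac{\N\q}M\Big).
$$
The primes $\q$ are much larger than the small primes, and $\sum_\q\theta_\q\asymp1$. On functions on $X$ fixed by all the $K_\q$, the operator $\tau_j$ is self-adjoint. It acts on characters by scalars of size $O(M)$. We write $\tau_j(\sigma)$ for its eigenvalue on an infinite-dimensional $\sigma$ unramified at these primes.

\begin{lem}\label{lem:RS}
We have $\tau_j(\sigma)\ll\log M+\log C(\sigma)$.
\end{lem}

\begin{proof}
Let $s=1+1/\log M$. The Dirichlet series $-L'/L(\cdot,\sigma\times\sigma)$ has nonnegative coefficients, so
$$
\sum_\q\theta_\q a_\sigma(\q)^2\ll-\frac{L'}L(s,\sigma\times\sigma).
$$
In the Hadamard expansion of the right-hand side \cite[Thm.~5.6]{IK}, the zeros contribute negatively to the real part. The pole contributes $\log M$, and the conductor and gamma factors contribute $O(\log C(\sigma))$. Both Hecke eigenvalues at $\q$ are $O(1+a_\sigma(\q)^2)$.
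\end{proof}

\begin{defn}
Let $I$ be a family of disjoint blocks, and let $\m_I$ be the product of their primes. We call $I$ \emph{good} if
$$
|\tau_1(\sigma)|,\ |\tau_2(\sigma)|\le P^{-3}
$$
for every infinite-dimensional $\sigma\subset L^2(X)$ which has a $K(\m_I)$-fixed vector and satisfies $\Omega_\sigma\le P^{10}$.
\end{defn}

Subfamilies of good families are good. The conductors involved may be exponentially large in $P$, so (Z2) alone gives nothing for sums of length $M$. Instead we remove the exceptional conductors by discarding primes, an idea used for Dirichlet characters in \cite{AGP}.

\begin{prop}\label{prop:good}
Every family $I_0$ of disjoint blocks has a good subfamily $I$ with
$$
\sum_{i\in I}|W_i|^{-1}\ge\frac12\sum_{i\in I_0}|W_i|^{-1}-O(1).
$$
\end{prop}

\begin{proof}
Consider all $\sigma$ with a $K(\m_{I_0})$-fixed vector and $\Omega_\sigma\le P^{10}$. Let $\pi$ range over these $\sigma$ and the cuspidal constituents of their adjoint lifts. Let $r(\pi)$ be the number of blocks containing a prime at which $\pi$ ramifies. The local conductor bounds of Section~\ref{sec:spectrum} give
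$$
C(\pi)\le P^{A_1(1+r(\pi))}
$$
for a constant $A_1\ge10$. Let $c_1>0$ be a small constant. Call $\pi$ \emph{exceptional} if $L(s,\pi)$ has a zero with $\Re s>1-c_1/\ell$ and $|\Im s|\le P^{10}$.

If $c_1$ is small enough, then no $\pi$ with $r(\pi)=0$ is exceptional. This follows from (Z2), since only finitely many quadratic characters are unramified outside $S$. By (Z1), the number of exceptional $\pi$ with $r(\pi)=r$ is $O(e^{A_0A_1c_1(1+r)})$, which is $O((3/2)^r)$ for small $c_1$.

Keep each block of $I_0$ independently with probability $\frac12$, and say that $\pi$ \emph{survives} if all the blocks at which it ramifies are kept. The expected number of exceptional survivors is $O(\sum_r(3/4)^r)=O(1)$. For each of them, discard one more block at which it ramifies. The expected weight of the remaining family is at least half the original weight, less $O(1)$. So there is a family $I$ of the required weight for which no exceptional $\pi$ survives.

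To see that $I$ is good, take $\sigma$ as in the definition, and let $\pi_1=\sigma$ and $\pi_2=\Ad\sigma$. The functions $L(s,\pi_j)$ are entire, have no zeros in the region above, and satisfy $\log C(\pi_j)\ll P$. The explicit formula \cite[\S5.5]{IK} gives
$$
\tau_j(\sigma)=-\sum_\rho\tilde g(\rho)M^{\rho-1}+O(PM^{-1/4}),
$$
where $\tilde g$ is the Mellin transform and $\rho$ runs over the nontrivial zeros of $L(s,\pi_j)$. The error accounts for the trivial zeros, the term $\N\q^{-1}$ in the eigenvalue of $T_{\q^2}$, the boundedly many primes dividing $\n$, and the higher prime powers. For the last two we use the exponent $7/64$ at unramified primes and the exponent $1/2$ for the local parameters of $\pi_j$ at ramified ones.

There are $O(P+\log(2+|y|))$ zeros with $|\Im\rho-y|\le1$ \cite[Prop.~5.7]{IK}, and $\tilde g$ decays rapidly. Hence
$$
\tau_j(\sigma)\ll P\big(M^{-c_1/\ell}+P^{-10}+M^{-1/4}\big).
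$$
Since $M^{-c_1/\ell}=P^{-c_1\ell}$, the family $I$ is good.
\end{proof}

\section{Non-concentration on small subspaces}\label{sec:proof}
Let $\phi$ be as in Theorem~\ref{thm:tech}. Choose a smooth $\beta\ge0$ on $G$, supported in the ball of radius $1/P$, with
$$
\norm\beta_2=1,\qquad\norm\beta_\infty\le P^{O(1)},\qquad\norm{\beta(y^{-1}\,\cdot)-\beta}_2\ll P\dist(y,1).
$$
Regard it as a function on $H=G\times K_\n$. Given a family $I$ of disjoint blocks, define operators $\Phi(x)\colon L^2(H)\to\CC^W$ by
$$
(\Phi(x)v)(\omega)=|W|^{-1/2}\int_H\phi(x\omega h)\beta(h)v(h)\,dh .
$$
Then $\norm\Phi=1$, and $T_{\q^j}\Phi=a(\q^j)\Phi$ at the primes of the amplifier. The center multiplies $\Phi$ by scalars of modulus one, so $\Phi\Phi^*$ and $\Phi^*\Phi$ are functions on $X$. By invariance of the measure on $X$,
\begin{equation}\label{eq:test}
\int_X\ip{f_x\Phi(x)}{\Phi(x)}dx=\int_X\int_Hf(xh^{-1})\beta(h)^2|\phi(x)|^2\,dh\,dx=\int_Xf|\phi|^2+O(P^{-1}).
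\end{equation}
Similarly $\int_X\norm{\Phi(x)v}^2dx=\norm{(\beta v).\phi}^2$. Quasirandomness, which is used only here, therefore gives
\begin{equation}\label{eq:right}
\Big\Vert\int_X\Phi^*\Phi\Big\Vert_\op\le Q^{-2}\norm\beta_\infty^2\le Q^{-1}\le|W|^{-1}.
\end{equation}

The next proposition says that large singular values carry almost none of the mass.

\begin{prop}\label{prop:flat}
Suppose that $I$ is good. Let $\Pi_0$ be an orthogonal projection of $\CC^W$ commuting with $K$, and put $\Phi_0=\Pi_0\Phi$. Let $t>0$ be such that $\int_X\Phi_0\Phi_0^*$ and $\int_X\Phi_0^*\Phi_0$ both have operator norm at most $t^2M^{-4}$. Then the function $\Psi(x)=\Phi_0(x)^{(t)}$ satisfies $\norm\Psi^2\ll P^{-1}$.
\end{prop}

\begin{proof}
By \eqref{eq:iwaniec} there is $j\in\{1,2\}$ with $\sum_\q\theta_\q|a(\q^j)|\gg1$. We also have $\ip{\Phi_0}\Psi\ge\norm\Psi^2$. Apply Lemma~\ref{lem:HS}(1) to $\Phi_0(x\gamma)$ and $\Psi(x)$ for $\gamma\in\Sigma_{\q^j}$, and then Cauchy--Schwarz in $x$, $\gamma$ and $\q$. This gives
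\begin{align}
\norm\Psi^2&\ll\sum_\q\theta_\q\big|\ip{T_{\q^j}\Phi_0}\Psi\big|\le\ip{\tau_j|\Phi_0|}{|\Psi|}^{1/2}\ip{\tau_j|\Phi_0^*|}{|\Psi^*|}^{1/2}\notag\\
&\le\big\Vert\tau_j|\Psi|\big\Vert^{1/2}\,\big\Vert\tau_j|\Psi^*|\big\Vert^{1/2}.\label{eq:amp}
\end{align}
We estimate both factors spectrally. For this we need the level, the frequency and the character components of $|\Psi|$ and $|\Psi^*|$.

\emph{Level and frequency of $|\Psi|$.} Translating $x$ by $K(\n)$ multiplies $\Phi_0(x)$ on the left by a permutation matrix, so $|\Psi|$ is $K(\n)$-invariant. For $y\in G$ near $1$ we have $\norm{y.\Phi-\Phi}\ll\norm{\nabla\phi}\dist(y,1)$. By parts (2) and (3) of Lemma~\ref{lem:HS}, the same bound holds for $|\Psi|$. Hence
\begin{equation}\label{eq:freqR}
\big\Vert\nabla|\Psi|\big\Vert\ll Q^A.
\end{equation}

\emph{Level and frequency of $|\Psi^*|$.} For $y\in H$, let $\Phi^y$ be defined like $\Phi$, with $\beta(y^{-1}\,\cdot)$ in place of $\beta$. A change of variable shows that $\Phi(xy)$ is $\Phi^y(x)$ multiplied on the right by a unitary operator of $L^2(H)$. Such a factor does not affect $|\Psi^*|$. Since $\norm{\Phi^y-\Phi}=\norm{\beta(y^{-1}\,\cdot)-\beta}_2$, Lemma~\ref{lem:HS} shows that $|\Psi^*|$ is $K_\n$-invariant and that
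\begin{equation}\label{eq:freqL}
\big\Vert\nabla|\Psi^*|\big\Vert\ll P.
\end{equation}
The other factors of $K$ conjugate $|\Psi^*|$ by permutation matrices. So its $(\omega,\omega')$ entry is fixed by the stabilizer of $\omega$ and $\omega'$ in $K$. In particular, $|\Psi^*|$ is $K(\m_I)$-invariant, and only $K$-invariant characters occur in it.

\emph{Characters.} We have just seen that $O(1)$ characters $\chi$ occur in either function. Put $R=\int_X\Phi_0^*\Phi_0$, which has trace at most $1$. Since $0\le\max(s-t,0)\le s^2/t$, the self-adjoint operator $R'=t\int_X\chi|\Psi|$ satisfies $-R\le R'\le R$. Therefore $\Tr\big((R-R')(R+R')\big)\ge0$, and
$$
\norm{R'}^2\le\norm R^2\le\norm R_\op\le t^2M^{-4}.
$$
The same argument applies to $|\Psi^*|$. So the characters contribute $O(M\cdot M^{-2})$ to each of the two norms in \eqref{eq:amp}.

\emph{The remaining spectrum.} We indicate projection to the $\sigma$-isotypic part by a subscript. Any function $\Xi$ satisfies $\sum_\sigma\Omega_\sigma\norm{\Xi_\sigma}^2\le\norm{\nabla\Xi}^2$. For all $\sigma$ occurring in $|\Psi|$ or $|\Psi^*|$, Lemma~\ref{lem:RS} and \eqref{eq:cond} give
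$$
\tau_j(\sigma)\ll P+\log(2+\Omega_\sigma).
$$
In particular $\tau_j(\sigma)^2\ll P^2(1+Q^{-2A}\Omega_\sigma)$, so \eqref{eq:freqR} gives $\Vert\tau_j|\Psi|\Vert\ll P$.

For the $\sigma$ occurring in $|\Psi^*|$, we use the goodness of $I$ when $\Omega_\sigma\le P^{10}$, and the displayed bound otherwise. This gives $\tau_j(\sigma)^2\ll P^{-6}+P^{-8}\Omega_\sigma$, so \eqref{eq:freqL} gives $\Vert\tau_j|\Psi^*|\Vert\ll P^{-3}$. Inserting the two estimates into \eqref{eq:amp} completes the proof.
\end{proof}

It remains to choose blocks for which $\Phi$ lies in an atypical part of the spectrum of $\cN$. A single prime will do unless $|a(\p)|$ is close to $1$, and we group the primes of that kind in pairs.

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
\emph{The mean of $\Phi\Phi^*$.} For any family $I$, the matrix $\Theta=\int_X\Phi\Phi^*$ has entries $|W|^{-1}\ip{\omega.\phi}{\omega'.\phi}$. It commutes with $K$. By \eqref{eq:mult} it factors as $\bigotimes_i\Theta_i$, where $\Theta_i$ is the corresponding positive matrix of trace one on $\CC^{W_i}$. Write
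$$
\mu_i=\ip{\Theta_iu_i}{u_i}\le1,\qquad y_\p=|a(\p)|\big(\N\p/|\Sigma_\p|\big)^{1/2}.
$$
Recall that $\sum_{\omega\in\Sigma_\p}\omega.\phi=\N\p^{1/2}a(\p)\phi$. For a block with one prime this gives $|W_i|\mu_i=y_\p^2$. For a block with two primes, we can choose the phases of $u_i$ on the two stars so that
$$
|W_i|\mu_i=\frac{\big(y_\p|\Sigma_\p|^{1/2}-y_{\p'}|\Sigma_{\p'}|^{1/2}\big)^2}{|\Sigma_\p|+|\Sigma_{\p'}|}.
$$
If $y_\p^2$, $y_{\p'}^2$ and $|\Sigma_\p|/|\Sigma_{\p'}|$ all lie in $[\frac12,2]$, this is at most $\frac13(2-2^{-1/2})^2<\frac23$.

\emph{Choice of the blocks.} Make each small prime with $y_\p^2\notin[\frac12,2]$ a block by itself. Pair off the other small primes within dyadic ranges of $|\Sigma_\p|$, discarding at most one prime in each range, and choose the phases as above. Call a block \emph{low} if $|W_i|\mu_i\le\frac23$ and \emph{high} if $|W_i|\mu_i\ge2$. Every block is one or the other.

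By \eqref{eq:mertens}, either the low blocks or the high blocks have $\sum|W_i|^{-1}\gg\log\ell$. By Proposition~\ref{prop:good}, so does a good subfamily of them. Removing blocks one at a time, we reach a good family $I$ for which
$$
L:=\max(L_0,L_1)\asymp\log\ell,\qquad\text{where } L_1=\sum_{i\in I}\mu_i .
$$
Its blocks are all low or all high, so $|L_1-L_0|\ge L/3$.

\emph{Reduction to a small subspace.} Let $J=\{y\ge0:|y-L_1|\le L/6\}$ and $\Pi=\one_J(\cN)$, so that Proposition~\ref{prop:few} applies. Since $\Theta$ is a tensor product,
$$
\norm{(\cN-L_1)\Phi}^2=\Tr\big(\Theta(\cN-L_1)^2\big)=\sum_i\mu_i(1-\mu_i)\le L .
$$
Hence $\norm{\Phi-\Pi\Phi}\ll L^{-1/2}$. Let $E_x$ be the projection onto the eigenvectors of $B_x=\Pi f_x\Pi$ counted in Proposition~\ref{prop:few}. By \eqref{eq:test},
\begin{equation}\label{eq:reduce}
\int_Xf|\phi|^2\ll L^{-1/2}+\int_X\norm{E_x\Phi(x)}^2dx .
\end{equation}

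\emph{Removing the large eigenvalues of $\Theta$.} By double transitivity, $\ip{\omega.\phi}{\omega'.\phi}$ takes a single real value on pairs of distinct points of $\Sigma_\p$, and by positivity this value is at least $-\N\p^{-1}$. The entries of $\Theta_i$ between two different stars are constant as well. So $\Theta_i$ preserves the functions with mean zero on each star, and on them it has eigenvalues at most $|W_i|^{-1}(1+O(|W_i|^{-1}))$. On the functions constant on each star its trace is
$$
|W_i|^{-1}\sum_{\p\in i}y_\p^2\ll|W_i|^{-1}+\mu_i .
$$
Since $\log^+$ of a product is at most the sum of the $\log^+$ of the factors, we obtain
$$
\Tr\big(\Theta\log^+(|W|\Theta)\big)\ll\sum_i\big(|W_i|^{-1}+\mu_i\big)\log|W_i|\ll L\ell .
$$
Let $\Pi_0$ be the spectral projection of $\Theta$ onto the eigenvalues at most $e^{\ell^2}/|W|$, and let $\Phi_0=\Pi_0\Phi$. By Markov's inequality, $\norm{\Phi-\Phi_0}^2\ll L/\ell$.

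\emph{Conclusion.} By the choice of $\Pi_0$ and by \eqref{eq:right}, Proposition~\ref{prop:flat} applies with
$$
t^2=M^4e^{\ell^2}/|W| .
$$
Write $\Phi=(\Phi-\Phi_0)+\Psi+(\Phi_0-\Psi)$. The last summand has operator norm at most $t$ at every point, and $E_x$ has rank at most $e^{-\ell^4}|W|$. Therefore
$$
\int_X\norm{E_x\Phi(x)}^2dx\ll\frac L\ell+\frac1P+e^{4\ell^3+\ell^2-\ell^4}\ll L^{-1/2}.
$$
As $L\asymp\log\log\log Q$, the theorem follows from \eqref{eq:reduce}.
\end{proof}

\end{document}
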